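\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}
\title{The Shimura correspondence for wild covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a $p$-adic field containing the $p$-th roots of unity, and let $\tG$ be a $p$-fold Brylinski--Deligne cover of a split reductive group over $K$ with simply connected derived group. Let $G'$ be the split linear group whose dual is the metaplectic dual group. We prove that the category of smooth representations of $G'$ of depth less than $v(p)/(2p-2)$ is equivalent to a product of Bernstein blocks of genuine representations of $\tG$. The equivalence commutes with parabolic induction and Jacquet functors, matches supercuspidal and tempered representations, and multiplies the Plancherel measure by an explicit power of $p$. It is induced by a Frobenius isogeny which exists only modulo $p$. As a special case we obtain, for every such cover, an analogue of the Weil representation in characteristic two and a Satake isomorphism.
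\end{abstract}

\maketitle

\section{Introduction}

The metaplectic group of Weil \cite{W} is hardest to understand at the prime two. In odd residual characteristic it splits over a hyperspecial maximal compact subgroup, and its smallest representations are built from those of finite symplectic groups. Over a $2$-adic field there is no such splitting. Gurevich and Hadani \cite{GH} showed that for a finite field $k$ of characteristic two the Weil representation belongs to a double cover of $Sp_{2n}(W_2(k))$, where $W_2(k)$ is the ring of Witt vectors of length two. Genestier and Lysenko \cite[Appendix B]{GL} recovered this representation by reduction from the $2$-adic one.

The same difficulty arises for any covering group whose degree is divisible by the residual characteristic. Such covers are called \textit{wild}. They cannot be avoided in arithmetic, since an $n$-fold cover over a number field is wild at every place dividing $n$.

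The genuine representations of a cover of $G$ are expected to be governed by those of a linear group $G'$ \cite{GG,We}, in the way that forms of half-integral weight are governed by forms of integral weight. One would like to know what relates the two groups at a wild place, and what replaces the Weil representation when $G$ is not symplectic. We answer both questions for covers of degree $p$, in a range of depths which always includes depth zero and grows linearly with the ramification of the field. The link is an inseparable isogeny from $G'$ to $G$ in characteristic $p$.

\subsection{Main results}

Let $K$ be a finite extension of $\Q_p$ containing $\mu_p$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field of order $q$. Normalize $v(\varpi)=1$ and $|\varpi|=q^{-1}$, and put
\[
e=v(p),\qquad \ell=e/(p-1),\qquad c=p\ell .
\]
These are positive integers. Let $\bG$ be a split reductive group with simply connected derived group, with split maximal torus $\mathbf T$, cocharacter lattice $Y$ and roots $\Phi$. Let $\tG$ be a Brylinski--Deligne cover of $G=\bG(K)$ of degree $p$. It determines a Weyl-invariant quadratic form $Q$ on $Y$, with polar form $B_Q$. Put
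\[
Y'=\{y\in Y: B_Q(y,Y)\subset p\Z\},\qquad n_\alpha=p/\gcd(p,Q(\alpha^\vee)).
\]
Let $\bG'$ be the split group with cocharacter lattice $Y'$, roots $\alpha'=\alpha/n_\alpha$ and coroots $n_\alpha\alpha^\vee$. Its dual group is the dual group of $\tG$ \cite{GG,Mc,We}. Write $G'=\bG'(K)$, and $T\subset G$, $T'\subset G'$ for the split tori. Finally put
\[
\kappa=\dim_{\mathbb F_p}(Y/Y')+\#\{\alpha\in\Phi:n_\alpha=p\},
\]
and give $\bG(\cO)$ and $\bG'(\cO)$ volume one.

\subsubsection{The correspondence}
Let $\Rep(G')_{<\ell/2}$ be the category of smooth complex representations whose irreducible subquotients have depth less than $\ell/2$.

\begin{theorem}\label{main}
There is an equivalence $\Sh$ from $\Rep(G')_{<\ell/2}$ onto a product of Bernstein blocks of genuine representations of $\tG$, and likewise for each Levi subgroup containing $T$, with the following properties.
\begin{enumerate}
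\item $\Sh$ commutes with normalized parabolic induction and with normalized Jacquet functors. In particular, $\Sh(\pi)$ is supercuspidal if and only if $\pi$ is.
\item For the torus, $\Sh$ is the usual correspondence of central characters along the isogeny $T'\to T$, normalized by a Weyl-invariant genuine character.
\item An irreducible $\pi$ is tempered if and only if $\Sh(\pi)$ is, and $\Sh$ multiplies the Plancherel measure by $|p|^{-\kappa/2}$. In particular, if $\bG$ is semisimple, then $\Sh(\pi)$ is square-integrable if and only if $\pi$ is, and the formal degrees satisfy
\[
\deg \Sh(\pi)=|p|^{-\kappa/2}\deg\pi .
\]
\end{enumerate}
\end{theorem}

There is no restriction on the root system, on $p$, or on the ramification of $K$. The image of $\Sh$ is described by explicit compact open subgroups, and the equivalence comes from an explicit isomorphism of Hecke algebras (Theorem \ref{hecke}).

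\subsubsection{The Weil representation of a wild cover}
Let $\tG_{\cO}$ be the preimage of $\bG(\cO)$, and let $\ind$ denote compact induction to $\tG$ or to $G'$.

\begin{theorem}\label{compact}
There is an injection $\sigma\mapsto\widetilde\sigma$ from the irreducible representations of $\bG'(\cO/\varpi^{\lceil \ell/2\rceil})$ to the irreducible genuine representations of $\tG_{\cO}$, such that
\[
\dim\widetilde\sigma=|p|^{-\kappa/2}\dim\sigma,\qquad \Sh(\ind\sigma)\simeq\ind\widetilde\sigma .
\]
In particular, the trivial representation gives a genuine representation $\rho$ of dimension $|p|^{-\kappa/2}$, and $\operatorname{End}_{\tG}(\ind\rho)$ is isomorphic to the complexified representation ring of the dual group of $\tG$.
\end{theorem}

The last assertion is a Satake isomorphism for wild covers. For the metaplectic cover of $Sp_{2n}$ over an unramified extension of $\Q_2$ we have $\kappa=2n$, so $\rho$ has the dimension $q^n$ of the Weil representation of \cite{GH}.

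\subsection{Earlier work}

For tame covers, Savin \cite{Sa1} identified the genuine Iwahori--Hecke algebra with that of a linear group, and McNamara \cite{Mc} proved the Satake isomorphism. Wang \cite{Wa} treats further principal series, and Le and Zhao \cite{LZ} construct depth-zero supercuspidal packets. Two families have correspondences in all depths, obtained by methods special to them: covers of $GL_n$, through the trace formula \cite{FK}, and the metaplectic group, through the theta correspondence \cite{GS}.

The work on Hecke algebras of wild covers that we know of concerns particular blocks of double covers. Takeda and Wood \cite{TW} treat the two blocks of the Weil representation of the metaplectic group. Loke and Savin \cite{LS} and Karasiewicz \cite{Kar} treat unramified principal series of simply laced groups over $\Q_2$. The closest work is that of Karasiewicz and Takeda \cite{KT1}, who construct types for these principal series over $2$-adic fields, extend them to $\tG_{\cO}$, and derive Shimura correspondences; see \cite{KT2} for tori. For simply laced double covers, a correspondence between finite groups of the kind in Theorem \ref{compact} is due to Savin \cite{Sa2} and is generalized in \cite{KT1}. Theorem \ref{main} applies to all root systems and all $p$, and to all blocks of $G'$ in the stated range, including the supercuspidal ones.

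The theorem has limits. We do not treat covers of composite degree, or the genuine representations which should come from inner forms of $G'$. We prove no character identity, and so do not compare $\Sh$ with the correspondences of \cite{FK,GS}. If $Y'\neq Y$, the bound $\ell/2$ cannot be raised beyond $\ell$, because $T'$ has characters of depth $\ell$ which are non-trivial on the kernel of $T'\to T$.

\subsection{The Frobenius isogeny}

The passage from the root datum of $\bG$ to that of $\bG'$ is an isogeny of root data in characteristic $p$. Hence there is a homomorphism $\bG'\to\bG$ over $\mathbb F_p$, given on root subgroups by $u\mapsto u^{n_\alpha}$. On the other hand, the cover splits over the Moy--Prasad groups $G_{x,c/2+}$. Since $c/2\le v(p)$, the isogeny makes sense modulo these groups. We show that the splitting extends over the image of the isogeny, and that essentially nothing else intertwines it. The second fact resembles Cartier's theorem that a function with zero differential is a $p$-th power.

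The outcome is simplest when $B_Q$ is non-degenerate modulo $p$. Then $\bG'\simeq\bG$ and the isogeny is the Frobenius map. If moreover $p$ is odd or $e$ is even, Theorem \ref{hecke}, at a point near the origin, gives an isomorphism of Hecke algebras of principal congruence subgroups
\[
\cH\big(\tG,\Gamma(\varpi^{\lceil p\ell/2\rceil})\big)\simeq\cH\big(G,\Gamma(\varpi^{\lceil \ell/2\rceil})\big),
\]
for a suitable lift of the subgroup on the left. This is reminiscent of Kazhdan's isomorphism for close fields \cite{Kaz}. For the cubic cover of $SL_2$ over $\Q_3(\mu_3)$, the group over which the splitting extends is the local form of Patterson's group $SL_2(\Z)\Gamma(3)$ \cite{Pa}. Its index in $SL_2(\cO)$ is $27=|3|^{-\kappa/2}$.

\subsection{Canonical intertwining operators}

The isogeny is not defined over $K$, so it can be applied only to compact subgroups. We apply it to all the Iwahori subgroups attached to an apartment, and connect the results by normalized averaging operators. This follows the use of averaging operators between Lagrangian models in \cite{GH}. When $p=2$ and $e$ is odd, which includes the setting of \cite{GH}, the action of the Weyl group has to be corrected by operator-valued Gauss sums.

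\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{s:covers} fixes the setting and treats the torus.
\item Section \ref{s:frob} constructs the compact subgroups and the Frobenius homomorphism, and proves the descent property.
\item Section \ref{s:int} introduces the intertwining operators and their relations.
\item Section \ref{s:hecke} proves the isomorphism of Hecke algebras.
\item Section \ref{s:shim} deduces Theorems \ref{main} and \ref{compact}.
\item Appendix \ref{s:app} contains the computations postponed in the text.
\end{itemize}

\section{Wild covers}\label{s:covers}

\subsection{General setting}

\subsubsection{The Hilbert symbol}
For real $s\ge0$, let $U_s$ and $U_{s+}$ be the groups of units with $v(u-1)\ge s$ and $v(u-1)>s$. For a unit $u$,
\begin{equation}\label{power}
v(u^p-1)=p\,v(u-1)\ \text{ if } v(u-1)<\ell,\qquad v(u^p-1)\ge c\ \text{ otherwise}.
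\end{equation}
Fix an embedding of $\mu_p$ in the unit circle $\bS\subset\C^\times$, and let $(a,b)$ be the Hilbert symbol of degree $p$. We use the classical relations \cite{Da}, \cite[Chapters XIV, XV]{Se}
\begin{equation}\label{hilb}
U_{c+1}\subset K^{\times p},\qquad U_i^\perp=U_{c+1-i}K^{\times p}\quad(1\le i\le c).
\end{equation}
Thus $(u,w)=1$ if $u,w\in U_1$ and $v(u-1)+v(w-1)>c$, while $(a,U_c)\ne1$ if $p\nmid v(a)$. Put $L=U_{c/2+}K^{\times p}$. Then $L^\perp=U_{c/2}K^{\times p}$, and this group contains $L$ and $-1$.

Call $K$ \textit{exceptional} if $p=2$ and $e$ is odd; equivalently, if $c/2$ is an integer prime to $p$. In that case $c/2=e$, and $U_e\cap L=U_{e+1}$ by (\ref{power}). So the symbol is non-degenerate on $U_e/U_{e+1}\simeq L^\perp/L$. In all other cases
\begin{equation}\label{nonexc}
U_{c/2}\subset (U_{\ell/2})^p\,U_{c/2+}.
\end{equation}

\subsubsection{The cover}
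Let $\hG$ be the push-out of $\tG$ along $\mu_p\to\bS$, and $\hT$ the preimage of $T$. A genuine representation is a smooth representation of $\tG$ on which $\mu_p$ acts through the chosen embedding; we extend it to $\hG$. Unipotent subgroups lift uniquely to $\tG$, and we identify them with their lifts. Fix a Chevalley system $x_\alpha$. The commutator formula and the formulas for conjugating root elements by the normalizer of $T$ then hold in $\tG$. Put
\[
w_\alpha(a)=x_\alpha(a)x_{-\alpha}(-1/a)x_\alpha(a),\qquad h_\alpha(a)=w_\alpha(a)w_\alpha(-1).
\]
We have $w_\alpha(a)^{-1}=w_\alpha(-a)$ and $w_\alpha(a)=w_{-\alpha}(-1/a)$, so that
\begin{equation}\label{bruhat}
x_\alpha(a)=x_{-\alpha}(1/a)\,w_\alpha(a)\,x_{-\alpha}(1/a).
\end{equation}
From \cite{BD} we need only the relations
\begin{equation}\label{bd}
h_\alpha(a)h_\alpha(b)=(a,b)^{Q(\alpha^\vee)}h_\alpha(ab),\qquad [y_1(a),y_2(b)]=(a,b)^{B_Q(y_1,y_2)},
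\end{equation}
where the commutator is taken between arbitrary lifts.

\begin{lemma}\label{sl2}
Let $a,b\in K^\times$ and $z=1+ab\ne0$. Then $(z,b)=(-a,z)$ and
\[
x_\alpha(a)x_{-\alpha}(b)=(z,b)^{Q(\alpha^\vee)}\,x_{-\alpha}(b/z)\,h_\alpha(z)\,x_\alpha(a/z).
\]
\end{lemma}

This standard identity is verified in \ref{p:sl2}.

\subsubsection{The linear group}
Objects attached to $\bG'$ carry a prime and are indexed by $\Phi$. The two groups have the same Weyl group $W$. The isogeny theorem \cite[9.6.5]{Sp} gives an isogeny $\mathrm{Fr}:\bG'_{\mathbb F_p}\to\bG_{\mathbb F_p}$ which induces the inclusion $Y'\subset Y$ and satisfies
\begin{equation}\label{fr}
\mathrm{Fr}(x'_\alpha(u))=x_\alpha(u^{n_\alpha})
\end{equation}
when $\pm\alpha$ is simple. For the other roots (\ref{fr}) holds up to a sign common to $\pm\alpha$. We choose the signs in the Chevalley system of $\bG'$ so that it holds for all roots.

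Depths of representations are rational numbers forming a discrete set \cite{MP1,MP2}. Fix an irrational number $r$ with $(\ell-1)/2<r<\ell/2$, such that no irreducible representation of $G'$ or of its Levi subgroups has depth in $[r,\ell/2)$.

\subsection{The torus}

Put $T_s=Y\otimes U_s$, and define $T_{s+}$ and $T'_s$ similarly. Let $\iota:T'\to T$ be induced by $Y'\subset Y$, and let $Z=\iota(T')\,T_{c/2+}$. Put $L_\alpha=L$ if $n_\alpha=p$, and $L_\alpha=K^\times$ if $n_\alpha=1$. Then $\alpha^\vee(L_\alpha)\subset Z$ and $\alpha(Z)\subset L_\alpha$.

\begin{lemma}\label{split}
There is a continuous splitting $\theta:Z\to\hT$ with $\theta(\alpha^\vee(a))=h_\alpha(a)$ for all $\alpha\in\Phi$ and $a\in L_\alpha$. Its image is normalized by every $w_\alpha(1)$.
\end{lemma}

The proof is given in \ref{p:split}. Fix such a $\theta$. It serves for all Levi subgroups containing $T$ as well. Define
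\[
\varphi=\theta\circ\iota,\qquad \Theta=\theta(T_{c/2+}),\qquad H=\varphi(T'_r)\,\Theta .
\]
Let $T^\flat$ be the preimage of $T_{c/2}$ in $\hT$. Put $\kappa_0=\dim Y/Y'$. Let $d=q^{\kappa_0/2}$ if $K$ is exceptional, and $d=1$ otherwise.

\begin{lemma}\label{torus}
\begin{enumerate}
\item $\varphi^{-1}(H)=T'_r$.
\item The center of $\hT$ is $\bS\varphi(T')$. The centralizer of $\Theta$ in $\hT$ is $T^\flat\varphi(T')$.
\item $T^\flat\cap\bS\theta(Z)\subset\bS H$. The group $\Lambda=T^\flat H/\bS H$ has order $d^2$, and its commutator pairing is non-degenerate.
\end{enumerate}
\end{lemma}

The proof is given in \ref{p:torus}.

Let $N^\flat\subset\hG$ be generated by $T^\flat$, $\varphi(T')$ and the $w_\alpha(1)$. It contains $H$ as a normal subgroup. Let $\cN$ be the group algebra of $N^\flat/H$ with the elements of $\bS$ identified with scalars, and with the antilinear involution $n^*=n^{-1}$. Let $\cM\subset\cN$ be the span of $T^\flat$. By Lemma \ref{torus} and the Stone--von Neumann theorem, $\cM$ is a matrix algebra of size $d$.

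\section{The Frobenius homomorphism}\label{s:frob}

\subsection{Compact subgroups}

The space $Y\otimes\mathbb R$ is an apartment for both $G$ and $G'$. At a point $x$, the \textit{depth} of $x_\alpha(a)$ is $v(a)+\alpha(x)$, and that of $x'_\alpha(u)$ is $v(u)+\alpha'(x)$. The substitution $a=u^{n_\alpha}$ multiplies depth by $n_\alpha$. The normalizer of $T$, and the normalizer $N'$ of $T'$, act on the apartment through $W\ltimes Y$ and $W\ltimes Y'$, in such a way that conjugation preserves depth.

Call $x$ \textit{generic} if $1$, $r$ and the values of the simple roots at $x$ are linearly independent over $\Q$. Generic points are dense and are permuted by $W\ltimes Y$. \emph{All points below are generic.} Let $I_x\subset G$ and $I'_x\subset G'$ be the Iwahori subgroups at $x$. Let $J'_x=G'_{x,r+}$, the normal subgroup of $I'_x$ generated by $T'_r$ and the root elements of depth greater than $r$. Put
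\begin{align*}
A_\alpha(x)&=\{a\in K: v(a)+\alpha(x)>c/2\},\\
B_\alpha(x,s)&=A_\alpha(x)+\{u^{n_\alpha}:v(u)+\alpha'(x)>s\}.
\end{align*}
Define three subgroups $D_x\subset J_x\subset E_x$ of $\hG$ by
\begin{align*}
D_x&=\langle\,\Theta,\ x_\alpha(A_\alpha(x)):\alpha\in\Phi\,\rangle,\\
J_x&=\langle\,H,\ x_\alpha(B_\alpha(x,r)):\alpha\in\Phi\,\rangle,\\
E_x&=\langle\,\varphi(T'_0)\Theta,\ x_\alpha(B_\alpha(x,0)):\alpha\in\Phi\,\rangle .
\end{align*}

\begin{theorem}[The Frobenius homomorphism]\label{frob}
\begin{enumerate}
\item The listed generating sets are subgroups. Each of $D_x,J_x,E_x$ is their product, taken in the order: positive roots, torus, negative roots. This holds for every positive system and every order within the two sets of roots. Each of the three groups maps isomorphically onto a compact open subgroup of $G$, and the image of $D_x$ is $G_{x,c/2+}$.
\item $D_x$ and $J_x$ are normal in $E_x$, and there is an isomorphism
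\[
\varphi_x:I'_x/J'_x\longrightarrow E_x/J_x,\qquad t\mapsto\varphi(t),\quad x'_\alpha(u)\mapsto x_\alpha(u^{n_\alpha}).
\]
\item $[T^\flat,E_x]\subset D_x$. Conjugation by $n\in N^\flat$ carries $D_x,J_x,E_x$ to $D_{nx},J_{nx},E_{nx}$.
\end{enumerate}
\end{theorem}

The proof is given in \ref{p:frob}. Factorization in the big cell of $G$ is unique, so intersections of these groups, also after multiplication by $\bS$ or $T^\flat$, can be computed factor by factor.

\subsection{The descent property}

Since $G_{x,c/2+}$ is normal in $I_x$, conjugation by $I_x$ carries $D_x$ into $\bS D_x$. We now determine when it preserves $D_x$. For $0<\delta<c/2$, let $D_x^\delta$ be the subgroup of $D_x$ lying over $G_{x,c-\delta}$. It is generated by $\theta(T_{c-\delta})$ and the root elements of depth at least $c-\delta$.

\begin{lemma}\label{detect}
Let $0<\delta<c/2$.
\begin{enumerate}
\item Every root element of depth greater than $\delta$ normalizes $D_x^\delta$.
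\item Suppose that $x_\alpha(a)$ has depth $\delta$, that $n_\alpha=p$ and that $p\nmid v(a)$. Then there is $x_{-\alpha}(b)\in D_x^\delta$ whose conjugate by $x_\alpha(a)$ lies in $\zeta D_x^\delta$ for some $\zeta\in\bS$, $\zeta\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x_\alpha(a)$ have depth greater than $\delta$. It suffices to see that it conjugates each generator of $D^\delta_x$ into $D_x$. This is clear for torus elements, and it follows from the commutator formula for roots other than $-\alpha$. For $x_{-\alpha}(b)$, Lemma \ref{sl2} gives the conjugate
\begin{equation}\label{conj}
(-a,z)^{Q(\alpha^\vee)}\,x_{-\alpha}(b/z)\,h_\alpha(z)\,x_\alpha(a/z-a),\qquad z=1+ab .
\end{equation}
The last three factors lie in $D_x$, and the symbol is trivial because $z\in U_{c+1}$.

(2) Choose $z\in U_c$ with $(-a,z)\ne1$ and put $b=(z-1)/a$. Now apply (\ref{conj}), noting that $p\nmid Q(\alpha^\vee)$.
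\end{proof}

\begin{proposition}[Descent]\label{descent}
Let $R$ and $R^-$ be the unipotent radicals of opposite parabolic subgroups containing $T$. If $g\in R\cap I_x$ and $g(R^-\cap D_x)g^{-1}\subset D_x$, then $g\in E_x$.
\end{proposition}

\begin{proof}
Suppose $g\notin E_x$. The hypothesis is preserved under left multiplication by $R\cap E_x$. Choose $g$ in its coset so that the least depth $\delta$ of its root components is as large as possible. Then $\delta<c/2$. Since $x$ is generic, different roots have different depths. So $g=g_1x_\alpha(a)$, where $x_\alpha(a)\in R$ has depth $\delta$ and $g_1$ is a product of root elements of greater depth.

If $n_\alpha=1$ or $p\mid v(a)$, there is $a_0\in B_\alpha(x,0)$ with $v(a-a_0)>v(a)$, because the residue field is perfect. Then $x_\alpha(-a_0)g$ contradicts the choice of $g$. Otherwise, the two parts of Lemma \ref{detect} give an element of $R^-\cap D_x$ which $g$ conjugates into $\zeta D_x$ with $\zeta\neq1$. This contradicts the hypothesis.
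\end{proof}

\section{Canonical intertwining operators}\label{s:int}

Let $\cH$ be the Hecke algebra whose non-degenerate modules are the genuine representations of $\tG$, and let $\cH'$ be the Hecke algebra of $G'$. Let $\ee_x\in\cH$ and $\ee'_x\in\cH'$ be the idempotents given by averaging over $J_x$ and $J'_x$. For $g\in\hG$ we have the usual criterion
\begin{equation}\label{crit}
\ee_yg\ee_x=0\iff gJ_xg^{-1}\text{ meets }\zeta J_y\text{ for some }\zeta\in\bS,\ \zeta\ne1 .
\end{equation}
Theorem \ref{frob}(1) therefore gives $\ee_y\ee_x\ne0$. For $g\in I'_x$ we identify the coset $\varphi_x(g)$ with the element $\varphi_x(g)\ee_x$ of $\ee_x\cH\ee_x$. Since $H\subset J_x$, these elements can be multiplied by elements of $\cN$. They commute with $\cM$.

\subsection{Walls}

We use three families of hyperplanes in the apartment:
\begin{itemize}
\item \textit{$I$-walls}, given by $\alpha'(x)=m$ with $m\in\Z$;
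\item \textit{$J$-walls}, given by $\alpha'(x)=r+m$ with $m\in\Z$;
\item \textit{Heisenberg walls}, given by $\alpha(x)=c/2-m$, where $n_\alpha=p$ and $m\in\Z\setminus p\Z$.
\end{itemize}
Each family is stable under $N'$. The Heisenberg wall of $(\alpha,m)$ is also that of $(-\alpha,c-m)$. A $J$-wall for $\alpha$ is neither a $J$-wall for $-\alpha$ nor a wall of another family. If $K$ is not exceptional, no Heisenberg wall is an $I$-wall. If $K$ is exceptional, the Heisenberg walls are exactly the $I$-walls of the roots with $n_\alpha=2$. We call the components of the complement of all the walls \textit{cells}.

The group $B_\alpha(x,s)$, for $s=0,r$, increases with $\alpha(x)$. It is unchanged when $A_\alpha(x)$ acquires the elements of valuation $m$, provided $n_\alpha\mid m$. Indeed, modulo $\varpi^{m+1}$ these elements are $n_\alpha$-th powers, and their depth is close to $c/2>n_\alpha r$. Hence $B_\alpha(x,r)$ changes only at $J$-walls and Heisenberg walls, and $B_\alpha(x,0)$ only at $I$-walls and Heisenberg walls. It follows that $I'_x$, $J'_x$, $E_x$, $J_x$ and $\varphi_x$ depend only on the cell of $x$.

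\subsection{The operators}

Let $h(y,x)$ be the number of Heisenberg walls between $x$ and $y$. Put
\[
\tau_{y,x}=q^{h(y,x)/2}\,\ee_y\ee_x,\qquad \tau'_{y,x}=\ee'_y\ee'_x .
\]

\begin{proposition}\label{tau}
\begin{enumerate}
\item If no wall separates $y$ from both $x$ and $z$, then $\tau_{z,y}\tau_{y,x}=\tau_{z,x}$.
\item If $x$ and $y$ lie in adjacent cells, then $J'_y\subset I'_x$, and $\tau_{x,y}\tau_{y,x}$ is the average of $\varphi_x(g)$ over $g\in J'_y$.
\item If $g\in I'_x\cap I'_y$, then $\varphi_y(g)\tau_{y,x}=\tau_{y,x}\varphi_x(g)$.
\end{enumerate}
\end{proposition}

The proof is given in \ref{p:tau}.

\subsection{Action of the normalizer}

Let $\Sigma_\alpha=U_e/U_{e+1}$ if $K$ is exceptional and $n_\alpha=2$, and let $\Sigma_\alpha=\{1\}$ otherwise. By (\ref{bd}), the class of $w_\alpha(u^{n_\alpha}\varepsilon)$ modulo $H$ is well defined for $\varepsilon\in\Sigma_\alpha$.

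\begin{proposition}\label{nu}
There is a homomorphism $\nu$ from $N'$ to the group of unitary elements of $\cN$ commuting with $\cM$, such that
\[
\nu(t)=\varphi(t)\quad(t\in T'),\qquad
\nu(w'_\alpha(u))=|\Sigma_\alpha|^{-1/2}\sum_{\varepsilon\in\Sigma_\alpha}w_\alpha(u^{n_\alpha}\varepsilon).
\]
For $n\in N'$ and $g\in I'_x$ it satisfies
\[
\nu(n)\tau_{y,x}=\tau_{ny,nx}\nu(n),\qquad \nu(n)\varphi_x(g)=\varphi_{nx}(ngn^{-1})\nu(n).
\]
\end{proposition}

The proof is given in \ref{p:nu}. Write $n\in N'$ as a word in elements $t\in T'$ and $w'_\alpha(1)$, and let $\tilde n\in N^\flat$ be the same word in the $\varphi(t)$ and $w_\alpha(1)$. Then $\tilde n$ acts on the apartment as $n$ does. Since $w_\alpha(\varepsilon)\in T^\flat w_\alpha(1)$, we have
\begin{equation}\label{lift}
\nu(n)\in\cM^\times\tilde n .
\end{equation}

\subsection{The rank one relation}

\begin{proposition}\label{rankone}
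Let $y$ and $z$ lie in adjacent cells separated by the $I$-wall $v(u)+\alpha'=0$, with $\alpha(y)>\alpha(z)$. Put $g=x'_\alpha(u)\in I'_y$, $g^-=x'_{-\alpha}(1/u)\in I'_z$ and $n=w'_\alpha(u)$. Then $nz$ lies in the cell of $y$, and
\[
\tau_{z,y}\,\varphi_y(g)\,\tau_{y,z}=\varphi_z(g^-)\,\tau_{z,y}\,\nu(n)\,\varphi_z(g^-).
\]
\end{proposition}

The proof is given in \ref{p:rankone}.

The identities of Propositions \ref{tau}--\ref{rankone} also hold in $\cH'$, with $\tau'$, $g\ee'_x$ and $n$ in place of $\tau$, $\varphi_x(g)$ and $\nu(n)$. There they follow at once from the factorization of $J'_x$, from the fact that $J'_x$ changes only at $J$-walls, where it grows or shrinks, and from $g=g^-ng^-$.

\section{The isomorphism of Hecke algebras}\label{s:hecke}

\begin{theorem}\label{hecke}
For all $x,y$ there is a linear map $\Psi:\ee'_y\cH'\ee'_x\to\ee_y\cH\ee_x$ such that
\begin{equation}\label{psi}
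\Psi(g_1\,\tau'_{y,nx}\,g_2\,n)=\varphi_y(g_1)\,\tau_{y,nx}\,\varphi_{nx}(g_2)\,\nu(n)
\end{equation}
for $n\in N'$, $g_1\in I'_y$ and $g_2\in I'_{nx}$. These maps respect products and adjoints, their images commute with $\cM$, and the map
\[
\cM\otimes\ee'_y\cH'\ee'_x\longrightarrow\ee_y\cH\ee_x,\qquad m\otimes f\mapsto m\Psi(f),
\]
is bijective.
\end{theorem}

\subsection{Definition of $\Psi$}

The group $G'$ is the disjoint union of the sets $I'_yI'_{nx}n$ for $n\in N'/T'_0$. The part of $\ee'_y\cH'\ee'_x$ supported on one of them has the basis $g_1\tau'_{y,nx}g_2n$, where $(g_1,g_2)$ runs over
\begin{equation}\label{orbits}
(I'_y/J'_y\times I'_{nx}/J'_{nx})\big/\sim,\qquad (g_1g,g_2)\sim(g_1,gg_2)\ \text{ for } g\in I'_y\cap I'_{nx}.
\end{equation}
By Proposition \ref{tau}(3), the right side of (\ref{psi}) depends only on the class of $(g_1,g_2)$. It is compatible with a change of $n$ within $T'_0n$, since $\nu=\varphi$ on $T'$. Thus $\Psi$ is well defined.

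By Proposition \ref{nu}, $\Psi$ turns left or right multiplication by an element of an Iwahori subgroup, or of $N'$, into multiplication by its image under $\varphi_y$, $\varphi_x$ or $\nu$. It respects adjoints because $\tau_{y,x}^*=\tau_{x,y}$ and $\nu$ is unitary. Every factor on the right of (\ref{psi}) commutes with $\cM$.

\subsection{Multiplicativity}

By Proposition \ref{tau}(1), each $\tau'$ and each $\tau$ is the product of the operators along a minimal gallery of cells. In view of the equivariance just noted, it suffices to prove
\begin{equation}\label{mult}
\Psi(\tau'_{z,y}\,g\,\tau'_{y,x})=\tau_{z,y}\,\varphi_y(g)\,\tau_{y,x}
\end{equation}
when $y$ and $z$ lie in adjacent cells and $g\in I'_y$. A left factor of $g$ belonging to $I'_y\cap I'_z$ can be moved to the front on both sides. So we may assume either that $g=1$, or that the wall between $y$ and $z$ is an $I$-wall and $g=x'_\alpha(u)$ is as in Proposition \ref{rankone}. Each of the following computations is valid both in $\cH$ and in $\cH'$, and ends with an expression on which $\Psi$ is known.

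Suppose $x$ is on the same side of the wall as $y$. Then $g\in I'_x$, and the right side of (\ref{mult}) equals $\tau_{z,x}\varphi_x(g)$.

Suppose $x$ is on the same side as $z$, so that $\tau_{y,x}=\tau_{y,z}\tau_{z,x}$. If $g=1$, the right side of (\ref{mult}) is the average of $\varphi_z(j)\tau_{z,x}$ over $j\in J'_y$, by Proposition \ref{tau}(2). If $g=x'_\alpha(u)$, then $g^-\in I'_z\cap I'_x$, and by Proposition \ref{rankone} the right side is
\begin{align*}
\varphi_z(g^-)\,\tau_{z,y}\,\nu(n)\,\varphi_z(g^-)\,\tau_{z,x}
&=\varphi_z(g^-)\,\tau_{z,y}\,\tau_{nz,nx}\,\nu(n)\,\varphi_x(g^-)\\
&=\varphi_z(g^-)\,\tau_{z,nx}\,\nu(n)\,\varphi_x(g^-).
\end{align*}
The last equality holds because $nz$ is in the cell of $y$ and $nx$ is on the side of $y$. This proves (\ref{mult}).

\subsection{Injectivity}\label{ss:inj}

By (\ref{lift}), the elements (\ref{psi}) and their multiples by $\cM$ are supported over $I_y\tilde nI_x$. These double cosets are distinct for distinct $n\in N'/T'_0$, because $W\ltimes Y'$ embeds in $W\ltimes Y$. Fix $n$ and put $z=nx$. By (\ref{lift}) again, it suffices to prove the linear independence of the elements
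\[
t\,\varphi_y(g_1)\,\ee_y\ee_z\,\varphi_z(g_2),
\]
where $t$ runs over representatives of $\Lambda$ and $(g_1,g_2)$ over (\ref{orbits}). Each is non-zero and is supported on a single double coset of $\bS J_y$ and $\bS J_z$. We show that these double cosets are distinct.

By Lemma \ref{torus}(3) and Theorem \ref{frob}, we have $T^\flat E_y/\bS J_y=\Lambda\times I'_y/J'_y$, and likewise for $z$. Two pairs in $T^\flat E_y/\bS J_y\times T^\flat E_z/\bS J_z$ give the same double coset only if one is obtained from the other by moving an element of $T^\flat E_y\cap T^\flat E_z$ across the product. For each root, $B_\alpha(y,0)\cap B_\alpha(z,0)$ is the group attached to whichever of $y,z$ has the smaller value of $\alpha$. Hence $T^\flat E_y\cap T^\flat E_z$ is generated by $T^\flat$, $J_y\cap J_z$, $\varphi(T'_0)$ and the $x_\alpha(u^{n_\alpha})$ with $x'_\alpha(u)\in I'_y\cap I'_z$. So each of its elements has image of the form $(\lambda,g)$ in both quotients, with the same $\lambda\in\Lambda$ and the same $g\in I'_y\cap I'_z$. In our pairs the second $\Lambda$-component is trivial, which forces $\lambda=1$. What remains is the equivalence in (\ref{orbits}).

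\subsection{Surjectivity}

Let $g\in\hG$ with $\ee_yg\ee_x\ne0$. By the Bruhat decomposition and (\ref{lift}), after right multiplication by a product of elements $w_\alpha(1)$ and a corresponding change of $x$, we may assume that $g$ lies over $I_ytI_x$ with $t\in T$. Choose a positive system for which $y-tx$ is dominant, and let $R^\pm$ be its maximal unipotent subgroups. Then $R^+\cap I_{tx}\subset I_y$ and $R^-\cap I_y\subset I_{tx}$. The Iwahori factorization gives
\[
g=g^+t_1g^-,\qquad g^+\in R^+\cap I_y,\quad g^-\in R^-\cap I_x,
\]
with $t_1\in\hT$ lying over $tT_0$.

Let $j\in R^-\cap D_y$. By dominance $t_1^{-1}jt_1\in R^-\cap D_x$, and this group is normalized by $g^-$. Therefore $g^+j(g^+)^{-1}\in gD_xg^{-1}$. The same element lies in $\bS D_y$, so by (\ref{crit}) it lies in $D_y$. Proposition \ref{descent} now gives $g^+\in E_y$. The same argument applied to $g^{-1}$ gives $g^-\in E_x$.

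It follows that $\ee_yt_1\ee_x\neq0$. As $\Theta\subset J_x\cap J_y$, the criterion (\ref{crit}) shows that $t_1$ centralizes $\Theta$. By Lemma \ref{torus}(2), $t_1\in T^\flat\varphi(T')$. Hence $\ee_yg\ee_x$ is the product of an element of $\cM$ and an element (\ref{psi}). This completes the proof of Theorem \ref{hecke}. \qed

\subsection{The trace}

\begin{lemma}\label{index}
The image of $E_x$ has index $d\,|p|^{-\kappa/2}$ in $I_x$.
\end{lemma}

The proof is given in \ref{p:index}. Fix a self-adjoint idempotent $m_0\in\cM$ of rank one.

\begin{proposition}\label{trace}
The map $f\mapsto m_0\Psi(f)$ is an isomorphism of $*$-algebras from $\ee'_x\cH'\ee'_x$ onto $(m_0\ee_x)\cH(m_0\ee_x)$, and
\[
(m_0\Psi(f))(1)=|p|^{-\kappa/2}f(1).
\]
\end{proposition}

\begin{proof}
The first assertion follows from Theorem \ref{hecke}. In the basis of Subsection \ref{ss:inj}, only $\ee_x$ is non-zero at the identity. Non-trivial elements of $\Lambda$ have trace zero in the matrix algebra $\cM$, so the coefficient of $1$ in $m_0$ is $1/d$. Thus
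\[
(m_0\Psi(f))(1)=\frac{\operatorname{vol}(J'_x)}{d\,\operatorname{vol}(J_x)}\,f(1).
\]
The groups $I_x$ and $I'_x$ have the same volume, because the Weyl groups agree. Moreover $[E_x:J_x]=[I'_x:J'_x]$. So the ratio of volumes is the index in Lemma \ref{index}.
\end{proof}

\section{The Shimura correspondence}\label{s:shim}

The theory of cuspidal support and the Bernstein decomposition hold for $\tG$ \cite{Be,KS}. In this section $P=MR$ is a parabolic subgroup with Levi factor $M\supset T$, and $P'=M'R'$ is the corresponding subgroup of $G'$. We write $i_P$ and $r_P$ for the normalized induction and Jacquet functors. The derived group of $M$ is simply connected, so everything above applies to $M$. Its objects carry a superscript $M$. Every cell for $M$ contains points generic for $G$, and we use only those.

\subsection{Bernstein blocks}

Choose $\lambda\in Y'$ on which the roots of $M$ vanish and the roots of $R$ are positive. Put $x_i=x+i\lambda$ for $i\ge0$. Then
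\[
J_{x_i}=(R\cap J_{x_i})\,J^M_x\,(R^-\cap J_{x_i}).
\]
The first factors increase to $R$, and the last decrease to $1$. Hence, for every genuine $V$, the projection $V\to r_PV$ induces an isomorphism
\begin{equation}\label{colim}
\varinjlim_i\ \ee_{x_i}V\ \simeq\ \ee^M_x\,r_PV,
\end{equation}
where the transition maps are given by $\ee_{x_{i+1}}$. Indeed, a vector fixed by $J^M_x$ is fixed by $R^-\cap J_{x_i}$ for large $i$, and averaging over $R\cap J_{x_i}$ does not change its image. A vector with image zero is killed by such an average for large $i$.

\begin{proposition}\label{blocks}
Let $V$ be an irreducible genuine representation, and let $(M,\sigma)$ be any representative of its cuspidal support with $M\supset T$. Then $\ee_xV\neq0$ for some $x$ if and only if $\ee^M_x\sigma\ne0$ for some $x$.
\end{proposition}

\begin{proof}
Choose $P$ with Levi factor $M$ such that $V\subset i_P\sigma$. Then $\sigma$ is a quotient of $r_PV$, and (\ref{colim}) gives one implication.

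Conversely, let $f\in i_P\sigma$ be non-zero and fixed by $J_x$. We have $G=\bigcup_{w\in W}PwI_x$. After translating $f$ by a product of elements $w_\alpha(1)$ and changing $x$, we may assume $f(g)\ne0$ for some $g\in R^-\cap I_x$. For $j\in R\cap D_x$ we have $f(g)=f(g\cdot g^{-1}jg)$ and $g^{-1}jg\in\bS D_x$. Hence $g^{-1}jg\in D_x$. By Proposition \ref{descent}, $g\in E_x$. So $g$ normalizes $J_x$, and $f(g)$ is fixed by $J^M_x$.
\end{proof}

Let $\cR$ be the category of genuine representations each of whose irreducible subquotients has a non-zero $J_x$-fixed vector for some $x$. The condition on $\sigma$ in Proposition \ref{blocks} is invariant under unramified twists. Therefore $\cR$ is a product of Bernstein blocks, and $i_P$ and $r_P$ restrict to functors between $\cR^M$ and $\cR$. The modules $\cH\ee_x$ form a family of finitely generated projective generators of $\cR$.

\subsection{The equivalence}

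An irreducible representation of $G'$ has a non-zero $J'_x$-fixed vector for some generic $x$ exactly when its depth is less than $r$. For if it has a vector fixed by $G'_{x_0,s+}$ with $s<r$, where $x_0$ is any point of the apartment, then this group contains $J'_x$ for all $x$ near $x_0$. The converse follows from the definition of depth. Depth is constant on Bernstein blocks \cite{MP2}. So the modules $\cH'\ee'_x$ form a family of finitely generated projective generators of $\Rep(G')_{<\ell/2}$.

Consequently $\pi\mapsto(\ee'_x\pi)_x$ identifies $\Rep(G')_{<\ell/2}$ with the category of systems of vector spaces carrying a compatible action of the spaces $\ee'_y\cH'\ee'_x$. The category $\cR$ has the same description in terms of the spaces $\ee_y\cH\ee_x$. Let $S=\cM m_0$, the simple $\cM$-module. Theorem \ref{hecke} yields an equivalence
\[
\Sh:\Rep(G')_{<\ell/2}\longrightarrow\cR,\qquad \ee_x\Sh(\pi)=S\otimes\ee'_x\pi,
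\]
in which $m\Psi(f)$ acts as $m\otimes f$.

For a character $\chi$ of $T'$ of depth less than $\ell/2$, the representation $\Sh^T(\chi)$ is irreducible, and $\varphi(t)$ acts on it by $\chi(t)$. By Lemma \ref{torus}(2) this specifies its central character, and hence the representation. The normalizing genuine character is the one trivial on $\varphi(T')$; it is Weyl-invariant by Lemma \ref{split}. This proves Theorem \ref{main}(2).

\subsection{Jacquet functors and induction}

Let $F:\mathbb R\to\Z$ be a step function which jumps by $+1$ at each point of $c/2-(\Z\setminus p\Z)$. Put $h_R(x)=\sum F(\alpha(x))$, summed over the roots of $R$ with $n_\alpha=p$. This function is invariant under the Weyl group of $M$. Since $F(\xi+p)=F(\xi)+p-1$, for $t\in T'$ we have
\[
q^{h_R(tx)-h_R(x)}=\prod_{\alpha\text{ in }R}|\alpha'(t)|^{n_\alpha-1}=\delta_P(\iota(t))/\delta_{P'}(t),
\]
where $\delta_P$ and $\delta_{P'}$ are the modulus characters. Let $j_x:\ee_xV\to\ee^M_xr_PV$ be the projection multiplied by $q^{-h_R(x)/2}$. It commutes with $\cM$ and with $\varphi_x(g)$ for $g\in I'_x\cap M'$. Moreover,
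\begin{align*}
\nu(n)\circ j_x&=j_{nx}\circ\delta_{P'}(n)^{-1/2}\nu(n) &&\text{for } n\in N'\cap M',\\
\tau^M_{y,x}\circ j_x&=j_y\circ\tau_{y,x} &&\text{if } \alpha(y)\ge\alpha(x)\text{ for all roots of }R .
\end{align*}
The first identity follows from the properties of $h_R$. For the second, note that $R^-\cap J_y\subset J_x$ and that $h(y,x)=h^M(y,x)+h_R(y)-h_R(x)$.

By (\ref{colim}), the maps $j_{x_i}$ identify $\ee^M_xr_PV$ with the direct limit of the $\ee_{x_i}V$ under the operators $\tau$. The identities above express the action of $\cM$, $\varphi_x(g)$, $\nu(n)$ and $\tau^M_{y,x}$ on these limits in terms of the system $(\ee_xV)_x$; for the last, replace $y$ by $y_i$ with $i$ large. These elements generate the spaces $\ee^M_y\cH^M\ee^M_x$. The same identities, with the unscaled projections, describe $r_{P'}\pi$ in terms of $(\ee'_x\pi)_x$. Hence
\[
r_P\circ\Sh\simeq\Sh^M\circ\, r_{P'} .
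\]
Passing to right adjoints gives $i_P\circ\Sh^M\simeq\Sh\circ\, i_{P'}$. This proves Theorem \ref{main}(1).

\subsection{The Plancherel measure}

We recall a result of Bushnell, Henniart and Kutzko \cite{BHK}. Let $\ee\neq0$ be a self-adjoint idempotent in $\cH$. Then $V\mapsto\ee V$ is a homeomorphism from the space of irreducible tempered $V$ with $\ee V\ne0$ onto the dual of the $C^*$-completion of $\ee\cH\ee$ in the regular representation defined by the trace $f\mapsto f(1)$. On this space the Plancherel measure $\mu$ is characterized by
\[
f(1)=\int\operatorname{tr}V(f)\,d\mu(V),\qquad f\in\ee\cH\ee .
\]
The proof uses only that the group is locally profinite, second countable, unimodular and liminal. These properties hold for $\tG$ \cite{Li}.

Apply this to $m_0\ee_x$ and to $\ee'_x$. By Proposition \ref{trace}, the two $*$-algebras are isomorphic and the traces differ by the factor $|p|^{-\kappa/2}$. The induced bijection of simple modules is $\Sh$, because $m_0\ee_x\Sh(\pi)=\ee'_x\pi$. Letting $x$ vary gives the assertions on temperedness and Plancherel measure. For a semisimple group, the square-integrable representations are the atoms of this measure, and their masses are the formal degrees. This proves Theorem \ref{main}(3). \qed

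\subsection{Proof of Theorem \ref{compact}}

Take $x$ close to the origin. Then $J'_x$ is the principal congruence subgroup of level $\lceil r\rceil=\lceil\ell/2\rceil$. The double cosets $I'_xnI'_x$ and $I_x\tilde nI_x$ lie in $\bG'(\cO)$ and $\bG(\cO)$ exactly when $n$ maps into $W$. So Theorem \ref{hecke} restricts to an isomorphism
\[
\cM\otimes\C[\bG'(\cO/\varpi^{\lceil\ell/2\rceil})]\simeq\ee_x\cH_{\cO}\ee_x ,
\]
where $\cH_{\cO}$ consists of the functions supported on $\tG_{\cO}$. Define $\widetilde\sigma$ as the irreducible representation with $\ee_x\widetilde\sigma=S\otimes\sigma$.

Let $f$ be a primitive idempotent for $\sigma$. Then $m_0\Psi(f)$ is a primitive idempotent for $\widetilde\sigma$. On a compact group of volume one, the value of a primitive idempotent at the identity is the dimension of its representation. So Proposition \ref{trace} gives the dimension formula. Next, $\ind\sigma=\cH'f$ and $\ind\widetilde\sigma=\cH m_0\Psi(f)$, and Theorem \ref{hecke} gives
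\[
\ee_y\cH m_0\Psi(f)=S\otimes\ee'_y\cH'f
\]
for all $y$. Hence $\Sh(\ind\sigma)\simeq\ind\widetilde\sigma$. The last assertion is now the classical Satake isomorphism for $G'$. \qed

\appendix

\section{Proofs of the technical statements}\label{s:app}

\subsection{Proof of Lemma \ref{sl2}}\label{p:sl2}

By (\ref{bruhat}), $x_\alpha(a)x_{-\alpha}(b)=x_{-\alpha}(1/a)w_\alpha(a)x_{-\alpha}(z/a)$. Substitute $x_{-\alpha}(z/a)=x_\alpha(a/z)w_\alpha(-a/z)x_\alpha(a/z)$. Moving the first $x_\alpha(a/z)$ past $w_\alpha(a)$ turns it into $x_{-\alpha}(-1/(az))$. The result is
\[
x_{-\alpha}(b/z)\,h_\alpha(a)h_\alpha(a/z)^{-1}\,x_\alpha(a/z).
\]
By (\ref{bd}), $h_\alpha(a)h_\alpha(a/z)^{-1}=(a/z,z)^{Q(\alpha^\vee)}h_\alpha(z)$. Finally $(a/z,z)=(-a,z)=(z,b)$, because $(-z,z)=1$ and $(-ab,z)=(1-z,z)=1$. \qed

\subsection{Proof of Lemma \ref{split}}\label{p:split}

By (\ref{bd}) and $(L,L)=1$, the preimage $\widehat Z$ of $Z$ is abelian, and $h_\alpha$ is a homomorphism on $L_\alpha$. The simple coroots are part of a basis of $Y$. So $\prod\alpha^\vee(a_\alpha)\mapsto\prod h_\alpha(a_\alpha)$, with $\alpha$ simple and $a_\alpha\in L_\alpha$, is a continuous splitting over a closed subgroup of $Z$. Splittings are the kernels of genuine characters, and characters extend from closed subgroups of $\widehat Z$. Hence this splitting extends to a splitting $\theta$ over $Z$.

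For $t\in\hT$ we have $t^{-1}w_\beta(1)t=w_\beta(\beta(t)^{-1})$, and so
\[
w_\beta(1)\,t\,w_\beta(1)^{-1}=t\,h_\beta(\beta(t)^{-1}).
\]
Since $\beta(Z)\subset L_\beta$, the group $\theta(Z)$ is normalized by $w_\beta(1)$ whenever it contains $h_\beta(L_\beta)$. This is the case for simple $\beta$. Conjugation by $w_\beta(1)$ sends $h_\alpha(a)$ to $h_\gamma(\eta a)h_\gamma(\eta)^{-1}$, where $\gamma=s_\beta\alpha$ and $\eta=\pm1$. For $a\in L_\alpha$ this equals $h_\gamma(a)$, because $-1\in L^\perp$. Therefore $\theta(Z)$ contains $h_\alpha(L_\alpha)$ for every root, and both assertions follow. \qed

\subsection{Proof of Lemma \ref{torus}}\label{p:torus}

Choose a basis $(y_i)$ of $Y$ such that the $py_i$ for $i\le\kappa_0$ and the $y_i$ for $i>\kappa_0$ form a basis of $Y'$. Call the first $\kappa_0$ coordinates of $\prod y_i(a_i)$ \textit{active}. The map $\iota$ raises the active coordinates to the $p$-th power and keeps the others. So $Z$ consists of the elements with active coordinates in $L$. The image of $H$ consists of those with active coordinates in $U_r^pU_{c/2+}$ and the other coordinates in $U_r$.

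By (\ref{power}), $u^p\in U_{c/2+}$ implies $u\in U_{\ell/2+}\subset U_r$. This gives (1).

The form $B_Q$ modulo $p$ is non-degenerate on $Y/Y'$. By (\ref{bd}), for a subgroup $X\subset K^\times$, an element of $\hT$ centralizes the preimage of $Y\otimes X$ if and only if its active coordinates lie in $X^\perp$. Taking $X=K^\times$ and $X=U_{c/2+}$ gives (2).

If $K$ is not exceptional, then $T^\flat\subset\bS H$ by (\ref{nonexc}). If $K$ is exceptional, the equality $U_e\cap L=U_{e+1}$ gives the inclusion in (3) and identifies $\Lambda$ with $(Y/Y')\otimes(U_e/U_{e+1})$. The commutator pairing is then the tensor product of two non-degenerate forms. \qed

\subsection{Proof of Theorem \ref{frob}}\label{p:frob}

We use a standard argument of Bruhat and Tits \cite[\S6]{BT} in the following form.

\begin{lemma}\label{product}
Let a group $\Gamma$ be generated by subgroups $X_0$ and $X_\alpha$, $\alpha\in\Phi$. Suppose that $X_0$ normalizes each $X_\alpha$, that $[X_\alpha,X_\beta]$ lies in the group generated by the $X_{i\alpha+j\beta}$ with $i,j\ge1$ whenever $\beta\ne-\alpha$, and that $X_\alpha X_{-\alpha}\subset X_{-\alpha}X_0X_\alpha$ for all $\alpha$. Then
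\[
\Gamma=\prod_{\alpha>0}X_\alpha\cdot X_0\cdot\prod_{\alpha<0}X_\alpha
\]
for every positive system and every order within the two products.
\end{lemma}

\begin{proof}
The group generated by the $X_\alpha$ with $\alpha>0$ has a central filtration by height, so it is their product in any order. Let $\alpha$ be simple, and place $X_\alpha$ and $X_{-\alpha}$ next to $X_0$. Since $X_\alpha X_0X_{-\alpha}=X_{-\alpha}X_0X_\alpha$, the displayed product is unchanged when the positive system is reflected in $\alpha$. So it is independent of the positive system. It is therefore stable under left multiplication by all the generators.
\end{proof}

We treat the three groups together by letting $s\in\{0,r,\infty\}$, with $B_\alpha(x,\infty)=A_\alpha(x)$ and $T'_\infty=1$. We drop $x$ from the notation. Put $X_0=\varphi(T'_s)\Theta$ and $X_\alpha=x_\alpha(B_\alpha(s))$. Since $e\ge c/2$,
\begin{equation}\label{absorb}
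pa\in A_\alpha\quad\text{and}\quad(U_{c/2}-1)a\subset A_\alpha\qquad\text{if $x_\alpha(a)$ has positive depth.}
\end{equation}

\subsubsection{Addition and the torus}
By (\ref{absorb}), $u\mapsto u^{n_\alpha}$ is additive modulo $A_\alpha$ on elements of positive depth. So $B_\alpha(s)$ is a group. Since $\alpha(\iota(t))=\alpha'(t)^{n_\alpha}$, the group $X_0$ normalizes $X_\alpha$. Modulo $A_\alpha$, the group $\Theta$ acts trivially and $\varphi(t)$ acts as $t$ does on $x'_\alpha(u)$.

\subsubsection{Commutators}
Let $\beta\ne\pm\alpha$. Write $[x_\alpha(a),x_\beta(b)]=\prod x_\gamma(P_\gamma(a,b))$, where $\gamma$ runs in a fixed order over the roots in the open cone spanned by $\alpha$ and $\beta$. Each $P_\gamma$ is an integer multiple, possibly zero, of a monomial of weight $\gamma$. Define $P'_\gamma$ in the same way for $G'$. Since $\mathrm{Fr}$ is a homomorphism,
\[
P_\gamma(u^{n_\alpha},w^{n_\beta})\equiv P'_\gamma(u,w)^{n_\gamma}\pmod{p\Z[u,w]} .
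\]
Let $x'_\alpha(u)$ and $x'_\beta(w)$ have depth greater than $s$ (with $u=w=0$ if $s=\infty$), and let $a\in u^{n_\alpha}+A_\alpha$ and $b\in w^{n_\beta}+A_\beta$. Then (\ref{absorb}) gives
\[
P_\gamma(a,b)\in P'_\gamma(u,w)^{n_\gamma}+A_\gamma\subset B_\gamma(s).
\]

\subsubsection{Opposite roots}
Now take $\beta=-\alpha$, and let $a=u^{n_\alpha}+a_1$ and $b=w^{n_\alpha}+b_1$ be non-zero, with $u,w$ as above, $a_1\in A_\alpha$ and $b_1\in A_{-\alpha}$. Put $z=1+ab$ and $z'=1+uw$. We claim that
\begin{equation}\label{key}
z\in z'^{\,n_\alpha}U_{c/2+}\qquad\text{and}\qquad(z,b)^{Q(\alpha^\vee)}=1 .
\end{equation}
This is clear if $n_\alpha=1$, so let $n_\alpha=p$. Let $\delta>0$ be the least of $c/2$ and the depths of $x_\alpha(u^p)$ and $x_{-\alpha}(w^p)$. We have
\[
z-z'^p\in a_1w^p+u^pb_1+a_1b_1+puw\,\cO .
\]
The first three terms have valuation greater than $c/2+\delta$. For the last,
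\[
v(puw)\ \ge\ e+\frac{2\delta}{p}\ =\ \frac c2+\delta+\Big(1-\frac2p\Big)\Big(\frac c2-\delta\Big)\ \ge\ \frac c2+\delta .
\]
Thus $z\in z'^pU_{c/2+\delta}$, and in particular $z\in L$. There are three cases for the symbol.
\begin{itemize}
\item If $\delta=c/2$, then $a\in A_\alpha$ and $b\in A_{-\alpha}$, so $z\in U_{c+1}\subset K^{\times p}$.
\item If $\delta$ is the depth of $x_{-\alpha}(w^p)$, then $b\in w^pU_{(c/2-\delta)+}$, and $(z,b)=1$ by (\ref{hilb}).
\item If $\delta$ is the depth of $x_\alpha(u^p)$, then $(a,z)=1$ for the same reason. Since $-1\in L^\perp$, we get $(z,b)=(-a,z)=1$.
\end{itemize}
This proves (\ref{key}). By Lemma \ref{sl2},
\[
x_\alpha(a)x_{-\alpha}(b)=x_{-\alpha}(b/z)\,h_\alpha(z)\,x_\alpha(a/z).
\]
By Lemma \ref{split}, $h_\alpha(z)\in\varphi(\alpha'^\vee(z'))\Theta\subset X_0$. By (\ref{absorb}), $a/z\in(u/z')^{n_\alpha}+A_\alpha$ and $b/z\in(w/z')^{n_\alpha}+A_{-\alpha}$.

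\subsubsection{Conclusion}
The hypotheses of Lemma \ref{product} have been verified, so the three groups factorize as stated. They meet $\bS$ trivially, because factorization in the big cell of $G$ is unique and $X_0\subset\theta(Z)$. This proves (1).

The group $E_x$ embeds in $I_x$, in which $G_{x,c/2+}$ is normal. So $D_x$ is normal in $E_x$. Consider the abstract group generated by $T'_0$ and the root subgroups of $I'_x$, subject to the relations for torus conjugation, commutators and opposite roots which hold in $G'$. By Lemma \ref{product} and the uniqueness of factorization in $G'$, this group is $I'_x$. The computations above show that the elements $\varphi(t)$ and $x_\alpha(u^{n_\alpha})$ satisfy these relations modulo $D_x$. We obtain a surjection $I'_x\to E_x/D_x$ which carries $J'_x$ onto $J_x/D_x$. Hence $J_x$ is normal and $\varphi_x$ is defined.

If $g\in I'_x$ maps into $J_x/D_x$, then by (1) so does each factor in its factorization. Every element of $x_\alpha(B_\alpha(r))$ has depth greater than $n_\alpha r$. Together with Lemma \ref{torus}(1), this shows $g\in J'_x$ and proves (2).

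The group $T^\flat$ commutes with $\theta(Z)$ by Lemma \ref{torus}(2), and with $x_\alpha(B_\alpha(0))$ modulo $x_\alpha(A_\alpha)$ by (\ref{absorb}). Conjugation by $\varphi(t)$ or $w_\beta(1)$ carries the generating subgroups at $x$ to those at the image of $x$; for the torus factor use Lemma \ref{split}. This proves (3). \qed

\subsection{Proof of Proposition \ref{tau}}\label{p:tau}

(1) Choose a positive system for which $z-x$ is dominant. The hypothesis gives $B_\alpha(y,r)\subset B_\alpha(z,r)$ for $\alpha>0$, and $B_\alpha(y,r)\subset B_\alpha(x,r)$ for $\alpha<0$. So $J_y=(J_y\cap J_z)(J_y\cap J_x)$, and $\ee_z\ee_y\ee_x=\ee_z\ee_x$. Also $h(z,x)=h(z,y)+h(y,x)$.

(2) At a $J$-wall, $I'_x=I'_y$ and $E_x=E_y$. One of $J_x,J_y$ contains the other, and the larger corresponds under Theorem \ref{frob}(2) to the larger of $J'_x,J'_y$. The assertion follows. At any other wall $J'_x=J'_y$, and we must show $\tau_{x,y}\tau_{y,x}=\ee_x$. This is trivial unless the wall is a Heisenberg wall $\alpha=c/2-m$, where we may take $\alpha(y)>\alpha(x)$ and $x$ close to the wall. Then
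\begin{equation}\label{cross}
J_y=(J_x\cap J_y)\,x_\alpha(\varpi^m\cO).
\end{equation}
So $\ee_x\ee_y\ee_x$ is the average of $\ee_xx_\alpha(a)\ee_x$ over $a\in\varpi^m\cO$. The terms with $v(a)>m$ equal $\ee_x$. Those with $v(a)=m$ vanish, by Lemma \ref{detect}(2) and (\ref{crit}). Hence $\ee_x\ee_y\ee_x=q^{-1}\ee_x$, as required.

(3) The group $I'_x\cap I'_y$ is generated by $T'_0$ and the root elements which it contains. For each such generator $g$, both $\varphi_x(g)$ and $\varphi_y(g)$ are represented by one element of $E_x\cap E_y$. That element commutes with $\ee_x$ and $\ee_y$. \qed

\subsection{Proof of Proposition \ref{nu}}\label{p:nu}

The group $N'$ is generated by $T'$ and the $w'_\alpha=w'_\alpha(1)$, with the relations
\begin{equation}\label{pres}
w'_\alpha tw_\alpha'^{-1}=s_\alpha(t),\qquad w_\alpha'^2=\alpha'^\vee(-1),\qquad w'_\beta w'_\alpha w_\beta'^{-1}=\gamma'^\vee(\eta)\,w'_\gamma ,
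\end{equation}
where $\gamma=s_\beta\alpha$ and $\eta=\eta_{\beta,\alpha}$ is a sign. These relations form a presentation, because modulo $T'$ they give a presentation of $W$ \cite[Theorem 2.4.3]{Ca}. Put
\[
W_\alpha=|\Sigma_\alpha|^{-1/2}\sum_{\varepsilon\in\Sigma_\alpha}w_\alpha(\varepsilon)\in\cN .
\]
We check (\ref{pres}) for $\varphi(t)$ and $W_\alpha$. The first relation holds term by term, by Lemmas \ref{split} and \ref{torus}(2).

Let $p$ be odd. Then $\cM=\C$, $W_\alpha=w_\alpha(1)$ and $\varphi(\alpha'^\vee(-1))=h_\alpha(-1)$. By (\ref{fr}), the signs $\eta$ are the same for $G$ and $G'$. So the remaining relations already hold in $\tG$.

Let $p=2$. Then $-1\in U_e\subset U_r$, so the torus elements $\varphi(\alpha'^\vee(-1))$ are trivial in $\cN$. The sum $W_\alpha$ is unchanged if all its arguments are multiplied by a fixed $\eta\in U_e$. Indeed, if $\Sigma_\alpha\ne\{1\}$ this permutes the terms. Otherwise $h_\alpha(\eta)\in H$, by $U_e\subset U_r$ when $n_\alpha=1$ and by (\ref{nonexc}) when $n_\alpha=2$. It follows that $W_\alpha^*=W_\alpha$, that $W_\alpha$ commutes with $T^\flat$, and that every term of $W_\beta$ conjugates $W_\alpha$ to $W_{s_\beta\alpha}$. It remains to show $W_\alpha W_\alpha^*=1$. This is clear if $\Sigma_\alpha=\{1\}$. Otherwise
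\[
W_\alpha W_\alpha^*=\frac1q\sum_{\varepsilon,\varepsilon'}h_\alpha(\varepsilon)h_\alpha(\varepsilon')^{-1}
=\frac1q\sum_{\delta\in\Sigma_\alpha}h_\alpha(\delta)\sum_{\varepsilon'\in\Sigma_\alpha}(\delta,\varepsilon')=1,
\]
since the symbol is non-degenerate on $U_e/U_{e+1}$.

Thus $\nu$ exists, is unitary and commutes with $\cM$. The formula for $\nu(w'_\alpha(u))$ follows from $w'_\alpha(u)=\alpha'^\vee(u)w'_\alpha$ and $h_\alpha(u^{n_\alpha})w_\alpha(\varepsilon)=w_\alpha(u^{n_\alpha}\varepsilon)$.

The identity for $\tau$ follows from Theorem \ref{frob}(3) and the invariance of the set of Heisenberg walls. It suffices to check the identity for $\varphi_x$ on generators of $N'$ and $I'_x$. It is immediate if either is a torus element. For $n=w'_\beta$ and $g=x'_\alpha(u)$, the factors $h_\beta(\varepsilon)$ act trivially by Theorem \ref{frob}(3). The signs produced on the two sides agree modulo $p$ by (\ref{fr}), which is enough by (\ref{absorb}). \qed

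\subsection{Proof of Proposition \ref{rankone}}\label{p:rankone}

The element $n$ acts as the reflection in the wall and preserves the set of walls. So it interchanges the two cells. Put $a=u^{n_\alpha}$. If the wall is not a Heisenberg wall, then $\ee_y=\ee_z$ and $\Sigma_\alpha=\{1\}$, and the assertion is (\ref{bruhat}).

Otherwise $K$ is exceptional, $n_\alpha=2$, and the wall is $\alpha=c/2-m$ with $m=v(2a)$. The element $x_\alpha(a)$ commutes with $\ee_y$. By (\ref{cross}), the left side of the relation is
\[
q\,\ee_z\ee_y\,x_\alpha(a)\,\ee_z=\sum_{\varepsilon\in U_e/U_{e+1}}\ee_z\,x_\alpha(a\varepsilon)\,\ee_z .
\]
Apply (\ref{bruhat}) to each term. Since $x_{-\alpha}(2a^{-1}\cO)\subset J_z$, each $x_{-\alpha}(1/(a\varepsilon))$ represents $\varphi_z(g^-)$. The sum is therefore
\[
\varphi_z(g^-)\,q^{1/2}\nu(n)\,\varphi_z(g^-)=\varphi_z(g^-)\,q^{1/2}\ee_z\ee_y\,\nu(n)\,\varphi_z(g^-),
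\]
which is the right side. \qed

\subsection{Proof of Lemma \ref{index}}\label{p:index}

The index is the product of the indices of the factors. Roots with $n_\alpha=1$ contribute nothing. A root with $n_\alpha=p$ contributes a factor $q$ for each integer $m$ prime to $p$ with $0<m+\alpha(x)<c/2$. After changing the sign of $m$, the root $-\alpha$ contributes those with $-c/2<m+\alpha(x)<0$. An interval of length $c$ with irrational endpoints contains $c-\ell=e$ integers prime to $p$. So the pair $\pm\alpha$ contributes $q^e=|p|^{-1}$.

The torus contributes $[\cO^\times:\cO^{\times p}U_{c/2+}]^{\kappa_0}$. By (\ref{power}), the index in brackets is $q^j$, where $j$ counts the integers $1\le m\le c/2$ prime to $p$. The symmetry $m\mapsto c-m$ shows that $j=(e+1)/2$ if $K$ is exceptional and $j=e/2$ otherwise. So the torus contributes $d\,|p|^{-\kappa_0/2}$. \qed

\end{document}
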